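\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\oT}{\overline T}
\newcommand{\ns}{{}^*}

\begin{document}
\title{Spherical configurations and sets of positive upper density in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq2$ and let $P$ be a finite subset of a sphere in $\R^d$. We prove that every measurable subset of $\R^d$ of positive upper Banach density contains an isometric copy of $\lm P$ for all large $\lm$. By an example of Graham, no other finite set has this property.

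In particular the conclusion holds for triangles and rectangles in the plane, and for a product of simplices of dimensions $k_1,\dots,k_\ell$ in $\R^{k_1+\cdots+k_\ell}$ when $k_1+\cdots+k_\ell\geq2$. This brings the theorems of Bourgain and of Lyall and Magyar down to the least possible dimension.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

For a measurable set $A\subseteq\R^d$, the quantity
\[
\delta^*(A)=\lim_{N\to\infty}\sup_{x\in\R^d}N^{-d}\,|A\cap(x+[0,N]^d)|
\]
is called its \emph{upper Banach density}. A planar set with $\delta^*(A)>0$ determines every large distance \cite{FKW,FM}. Bourgain \cite{B} extended this from pairs of points to non-degenerate $k$-dimensional simplices in $\R^d$, for $d\geq k+1$.

Lyall and Magyar \cite{LM1} went beyond simplices. They treated rectangles for $d\geq4$, and products of two simplices of dimensions $k_1,k_2$ for $d\geq k_1+k_2+6$. Durcik and Kova\v c \cite{DK} treated $\ell$-dimensional boxes in $\R^{5\ell}$. The strongest earlier result of this kind known to us is the following; see \cite{DS} for a quantitative version.

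\begin{thm}[Lyall and Magyar \cite{LM2}]\label{LM}
Let $\Delta_j$ be a non-degenerate simplex of dimension $k_j$ for $1\leq j\leq\ell$, and let $d=k_1+\cdots+k_\ell+\ell$.

Every $A\subseteq\R^d$ with $\delta^*(A)>0$ contains an isometric copy of $\lm(\Delta_1\times\cdots\times\Delta_\ell)$ for all large $\lm$.
\end{thm}

A finite set is \emph{spherical} if it lies on a sphere. Simplices are spherical, and so are products of spherical sets. Graham \cite{Gr}, extending an example from \cite{B}, showed that no such theorem holds for a non-spherical set. (If approximate copies are allowed, then every finite set works, by Ziegler \cite{Z}.)

This leaves two questions. Does every spherical set work when $d$ is large enough? This is asked, for instance, in \cite[Section 1.1]{LM2}. And are any extra dimensions needed? To our knowledge the second question was open even for triangles in $\R^2$ and for squares in $\R^3$.

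\subsection{Main Results}

We answer both questions.

\begin{thm}\label{Main}
Let $d\geq2$ and let $P\subseteq\R^d$ be finite. The following are equivalent.
\begin{itemize}
\item[(i)] $P$ is spherical.
\item[(ii)] For every measurable $A\subseteq\R^d$ with $\delta^*(A)>0$ there is $\lm_0=\lm_0(A,P)$ such that $A$ contains an isometric copy of $\lm P$ for all $\lm\geq\lm_0$.
\end{itemize}
\end{thm}

\begin{cor}
Statement \emph{(ii)} holds for all non-degenerate triangles, rectangles and cyclic polygons in $\R^2$. It holds for every product of non-degenerate simplices of dimensions $k_1,\dots,k_\ell$ in $\R^d$ whenever $d\geq\max\{k_1+\cdots+k_\ell,\,2\}$.
\end{cor}

These dimensions are optimal. The configuration must fit in $\R^d$, and the set $\Z+[0,1/4]$ rules out $d=1$.

The copies found in \cite{LM1,LM2} respect a prescribed splitting of $\R^d$. We can keep this feature, and we also find a positive proportion of copies. The implication from (i) to (ii) above is the case $\ell=1$ of the next theorem. All integrals over compact groups are taken with respect to Haar probability measure.

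\begin{thm}\label{Prod}
Let $P_j\subseteq\R^{d_j}$ be spherical, with $d_j\geq2$ for $1\leq j\leq\ell$. Put $P=P_1\times\cdots\times P_\ell\subseteq\R^d$ and $K=SO(d_1)\times\cdots\times SO(d_\ell)$, where $d=d_1+\cdots+d_\ell$.

If $A\subseteq\R^d$ and $\delta^*(A)>0$, then for all $\lm\geq\lm_0(A,P)$
\[
\int_K\delta^*\Bigl(\bigcap_{v\in P}(A-\lm Uv)\Bigr)\,dU\geq c>0,
\]
where $c$ depends only on $\delta^*(A)$ and the number of points of $P$. In particular $A$ contains a set $P_1'\times\cdots\times P_\ell'$ with each $P_j'\subseteq\R^{d_j}$ isometric to $\lm P_j$.
\end{thm}

For a simplex of dimension $k_j$ this allows $d_j=\max\{k_j,2\}$, which is again optimal. The corresponding values are $k_j+3$ in \cite{LM1} and $k_j+1$ in \cite{LM2}. Unlike those papers, we obtain no explicit bounds.

The situation for arbitrary, possibly non-measurable, colourings is different. P\'alv\"olgyi \cite{Pa} has exhibited a cyclic heptagon that is not Ramsey; see also the classification in \cite{OAI}.

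\subsection{Outline of Paper}

The main point is Proposition \ref{Cont}: for spherical $P$, the count of copies of $tP$ is continuous in $t$, \emph{uniformly over all bounded functions}. In Section \ref{red} we deduce the theorems from this and from known results on multiple recurrence. Comparing an exact count with a thickened one, to which Szemer\'edi's theorem applies, is an idea from \cite{CMP,DK}.

In Section \ref{three} we reduce Proposition \ref{Cont} to three statements about functions that are nilsequences on small cubes. Two of them are proved in Section \ref{GvN}, using the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and a concatenation theorem of Tao and Ziegler \cite{TZ}. The third occupies Sections \ref{Rel} and \ref{Nil}. The hypothesis that $P$ is spherical enters only through Lemma \ref{sphere}.

\section{Proof of Theorems \ref{Main} and \ref{Prod}}\label{red}

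\subsection{Reduction to a continuity estimate on the torus}

\begin{defn}[Counting Functions]
Let $P=\{v_0,\dots,v_n\}\subseteq\R^d$ and $\T^d=\R^d/\Z^d$. For a tuple $f=(f_0,\dots,f_n)$ of bounded measurable real functions on $\T^d$, set
\[
T_t(f)=\int_{SO(d)}\int_{\T^d}\prod_{i=0}^nf_i(x+tUv_i)\,dx\,dU,
\qquad
\oT_\tau(f)=\frac1\tau\int_1^{1+\tau}T_t(f)\,dt.
\]
For functions on $\R^d$, define $T_t^{\R}(f)$ in the same way, with $x$ ranging over $\R^d$.
\end{defn}

These forms do not change when $P$ is translated.

\begin{propn}[Uniform continuity]\label{Cont}
If $d\geq2$ and $P\subseteq\R^d$ is spherical, then
\[
\omega(\tau):=\sup_{|f_0|,\dots,|f_n|\leq1}|T_1(f)-\oT_\tau(f)|\longrightarrow0\qquad\text{as }\tau\to0.
\]
\end{propn}

\begin{cor}\label{ContR}
Let $P$ be as above. For each $\eps>0$ there is $\kappa>0$ such that
\[
|T^\R_\lm(f)-T^\R_{\lm'}(f)|\leq\eps N^d
\]
whenever $|f_i|\leq1$, $f_0$ is supported in a cube of side $N$, and $0<\lm\leq\lm'\leq(1+\kappa)\lm\leq N$.
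\end{cor}

\begin{proof}
We may assume that $v_0=0$ and that $P$ has diameter at most $1/10$, provided we allow $\lm,\lm'=O(N)$. Rescale $\R^d$ by $\lm$, and cut $f_0$ into $O((N/\lm)^d)$ pieces supported in cubes of side $1/2$. For one such piece and $t\leq2$, only the values of the $f_i$ on the concentric unit cube matter. We may therefore regard these functions as living on $\T^d$. Summing over the pieces gives, for $\tau\leq1$,
\[
T^\R_\lm(f)=\frac1\tau\int_1^{1+\tau}T^\R_{\lm t}(f)\,dt+O(\omega(\tau)N^d).
\]
The same holds for $\lm'$, and the two averages differ by $O(\kappa N^d/\tau)$. Choose first $\tau$ and then $\kappa$.
\end{proof}

\subsection{Proof that Proposition \ref{Cont} implies Theorem \ref{Prod}}

Write $P=\{v_0,\dots,v_n\}$ with $v_0=0$. Choose cubes $Q_j$, with sides tending to infinity, on which the density of $A$ tends to $\delta^*(A)$. Taking limits along a fixed non-principal ultrafilter, put
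\[
h(\lm)=\lim_j\frac1{|Q_j|}\int_K\int_{Q_j}\prod_{i=0}^n1_A(x+\lm Uv_i)\,dx\,dU.
\]
If we freeze the variables belonging to all factors of $\R^d$ but one, the remaining integral is of the kind covered by Corollary \ref{ContR}. We can thus change the dilation in one factor at a time. It follows that for each $\eps>0$ there is $\kappa>0$ with
\begin{equation}\label{slow}
|h(\lm)-h(\lm')|\leq\eps\qquad\text{whenever }\lm\leq\lm'\leq(1+\kappa)\lm.
\end{equation}

Push the normalized measure on $Q_j\times K$ forward to $\{0,1\}^{\Z^n}$ by the map
\[
(x,U)\mapsto\bigl(1_A(x+U(a_1v_1+\cdots+a_nv_n))\bigr)_{a\in\Z^n}.
\]
Let $\mu$ be the weak limit of these measures along the ultrafilter. It is invariant under the coordinate shifts $S_1,\dots,S_n$. The set $B$ of arrays with entry $1$ at the origin satisfies $\mu(B)=\delta^*(A)$ and
\[
h(m)=\mu(B\cap S_1^{-m}B\cap\cdots\cap S_n^{-m}B)\qquad(m=1,2,\dots).
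\]
The Ces\`aro means of such a sequence converge, by Tao \cite{T}. Their limit $c_0$ is positive, by Furstenberg and Katznelson \cite{FK}, and is bounded below in terms of $\mu(B)$ and $n$ alone \cite{BHMP}.

Hence the mean of $h(m)$ over $\lm\leq m\leq(1+\kappa)\lm$ tends to $c_0$, and \eqref{slow} gives $h(\lm)\to c_0$ as $\lm\to\infty$. By Fatou's lemma the integral in Theorem \ref{Prod} is at least $h(\lm)$. \qed

\subsection{Non-spherical sets}

To finish the proof of Theorem \ref{Main} we recall the example from \cite{Gr}. If $P$ is not spherical, then $|v|^2$ does not agree on $P$ with an affine function. So there are reals $c_i$ with $\sum c_i=0$, $\sum c_iv_i=0$ and $\sum c_i|v_i|^2=1$. Every isometric copy $(x_i)$ of $\lm P$ then satisfies $\sum c_i|x_i|^2=\lm^2$.

Let $S$ be the set of $s\geq0$ such that each $c_is$ is within $1/(4n+4)$ of an integer. It contains intervals of a fixed length with bounded gaps. The set $\{x:|x|^2\in S\}$ therefore has positive upper density, and it contains no copy of $\lm P$ when $\lm^2\in\Z+\frac12$. \qed

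\section{Proof of Proposition \ref{Cont}}\label{three}

From now on the points $v_0,\dots,v_n$ are distinct and lie on a sphere centred at the origin. By adding points, together with functions equal to $1$, we may assume that $n\geq2$.

Fix a two-dimensional subspace $\Pi\cong\mathbb C$ such that orthogonal projection onto $\Pi$ is injective on $P$. Let $X\in\mathfrak{so}(d)$ act as multiplication by $\sqrt{-1}$ on $\Pi$ and as zero on $\Pi^\perp$. Then
\begin{equation}\label{X}
X(v_i-v_j)\neq0\quad(i\neq j),\qquad
|(e^{\theta X}-e^{\theta'X})w|=2|Xw|\,\bigl|\sin\tfrac{\theta-\theta'}2\bigr|.
\end{equation}
We write $\sigma$ for the normalized measure on the unit sphere, so that $|\widehat\sigma(\xi)|\leq C|\xi|^{-1/2}$.

\subsection{Local nilsequences}

As in \cite{GTZ,TZ}, we work in an ultrapower. \emph{Standard} objects are ordinary ones, \emph{internal} objects are ultralimits of sequences of standard ones, and $\ns S$ is the ultrapower of $S$. The constants in $O(\cdot)$ are standard, and $a\approx b$ means that $a-b$ is infinitesimal. The scales $\tau,r,R,\rho$ are positive infinitesimals.

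Let $\Omega$ be $\ns\T^d$ with Loeb measure. Each element of $L^\infty(\Omega)$ agrees almost everywhere with the standard part of an internal function obeying the same bound. The forms $T_t$ and $\oT_\tau$ are bounded by $\|f_i\|_1\prod_{j\neq i}\|f_j\|_\infty$. Their standard parts thus define multilinear forms on $L^\infty(\Omega)$ with the same bound, which we denote by the same symbols.

A \emph{nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. We write $\fg$ for the Lie algebra and $G=G_{(1)}\supseteq G_{(2)}\supseteq\cdots$ for the lower central series. A connected subgroup, or its Lie algebra, is \emph{rational} if the subgroup meets $\Gamma$ in a lattice. The centre and the groups $G_{(k)}$ are rational. See \cite[Chapter 5]{CG} for these and other basic facts.

A map $\phi:\R^m\to G$ is \emph{polynomial} if $\log\phi$ is a polynomial. Such maps form a group, by the Baker--Campbell--Hausdorff formula. Below, nilmanifolds and continuous functions on them are always standard. Polynomial maps are internal, with standard degree but with coefficients of arbitrary size.

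\begin{defn}[Local nilsequences]
Partition $\ns\T^d$ into dyadic cubes $Q$ whose common side length lies in $(r/2,r]$. An \emph{$r$-local nilsequence} is a function of the form
\[
z(x)=F(\phi_Q(x)\Gamma)\qquad(x\in Q),
\]
where $F:G/\Gamma\to\R$ is continuous and $(\phi_Q)$ is an internal family of polynomial maps of degree $O(1)$.

Let $\ZZ_r$ be the $\sigma$-algebra on $\Omega$ generated by the standard parts of all such functions. Write $E_r$ for conditional expectation on $\ZZ_r$, applied to tuples entry by entry.
\end{defn}

The $\sigma$-algebras $\ZZ_r$ increase as $r$ decreases. The $r$-local nilsequences form an algebra which is closed under truncation. Hence a $\ZZ_r$-measurable function bounded by $1$ is an $L^1$ limit of $r$-local nilsequences bounded by $1$.

\subsection{Three propositions}

Here $f$ denotes a tuple in $L^\infty(\Omega)$.

\begin{propn}[The thickened count]\label{Thick}
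If $r\leq\tau^c$ for some standard $c>0$, then $\oT_\tau(f)=\oT_\tau(E_rf)$.
\end{propn}

\begin{propn}[Relative pairwise independence]\label{Pair}
Let $i\neq j$. If $E_{r^2}f_i=0$ and $f_l$ is $\ZZ_r$-measurable for all $l\notin\{i,j\}$, then $T_1(f)=0$.
\end{propn}

\begin{propn}[Continuity for local nilsequences]\label{Stable}
There is a standard $D=D(P)\geq1$ such that $T_t(z)\approx T_1(z)$ whenever $z_0,\dots,z_n$ are $r$-local nilsequences and $|t-1|\leq r^D$.
\end{propn}

It is essential that $D$ does not depend on the nilmanifolds or on the degrees of the polynomial maps.

\subsection{Proof that Propositions \ref{Thick}--\ref{Stable} imply Proposition \ref{Cont}}

Fix an internal tuple $f$ with $|f_i|\leq1$, and let $H(\tau)$ be the standard part of $\oT_\tau(f)$. We must show that $H(\tau)\approx T_1(f)$ for every infinitesimal $\tau$. For a fixed standard tuple, $T_t$ is continuous in $t$. By transfer, $H(\tau)\approx T_1(f)$ for some infinitesimal $\tau$. It therefore suffices to prove that $H$ is constant on the positive infinitesimals.

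\smallskip
\emph{Step 1: $H$ is the exact count of a conditional expectation.}
Propositions \ref{Thick} and \ref{Stable} give $H(\tau)=T_1(E_rf)$ whenever $\tau^{1/D}\leq r\leq\tau^c$ for some standard $c>0$. Let $C\geq1$ be standard. Using the pair $(\tau^C,\tau^{1/D})$ in place of $(\tau,r)$, we see that $H(\tau^C)$ does not depend on $C$. Using the pair $(\tau^{CD},\tau^C)$, we then get $H(\tau)=T_1(E_{\tau^C}f)$.

Let $E_\tau^+$ be conditional expectation on $\bigvee_{C}\ZZ_{\tau^C}$. By martingale convergence,
\[
H(\tau)=T_1(E_\tau^+f).
\]

\emph{Step 2: increments of $H$ are small compared with increments of energy.}
Put $\EE(\tau)=\sum_i\|E^+_\tau f_i\|_2^2\in[0,n+1]$. We claim that for each standard $\eps>0$ there is a standard $0<\delta\leq1$ such that
\begin{equation}\label{flat}
|\EE(\tau')-\EE(\tau)|\leq\delta\quad\Longrightarrow\quad|H(\tau')-H(\tau)|\leq\eps\delta.
\end{equation}
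Suppose that $\tau'<\tau$, and write $E^+_{\tau'}f_i=E^+_\tau f_i+b_i$. Then $|b_i|\leq2$, $E_\tau^+b_i=0$ and $\sum\|b_i\|_2^2\leq\delta$. Expand $T_1(E^+_{\tau'}f)$ by multilinearity. The terms with exactly one or two of the $b_i$ vanish. This follows from Proposition \ref{Pair}, on approximating each $E_\tau^+f_l$ by $E_{\tau^C}f_l$. So only terms of at least third order remain, as in Mossel's work \cite{Mo} on pairwise independent distributions.

Let $\kappa>0$ and $M\geq1$ be standard, and let $S_i=\{|b_i|>\kappa\}$, a set of measure at most $\delta/\kappa^2$. With each function evaluated at its own vertex,
\[
|b_ib_jb_l|\leq\kappa(b_i^2+b_j^2+b_l^2)+8\cdot1_{S_i}1_{S_j}.
\]
For measurable $S,S'\subseteq\T^d$ and $i\neq j$, splitting the Fourier series at $|\xi|=M$ gives
\[
\iint1_S(x+Uv_i)1_{S'}(x+Uv_j)\,dx\,dU\leq CM^d|S||S'|+CM^{-1/2}(|S||S'|)^{1/2}.
\]
This inequality transfers to $\Omega$. Hence
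\[
|H(\tau')-H(\tau)|\leq C_P\bigl(\kappa+\kappa^{-2}M^{-1/2}+\kappa^{-4}M^d\delta\bigr)\delta.
\]
Choosing $\kappa$, $M$ and $\delta$ in this order proves \eqref{flat}.

\smallskip
\emph{Step 3: conclusion.}
Cover $[0,n+1]$ by at most $(n+2)/\delta$ intervals of length $\delta$. By \eqref{flat}, the range of $H$ is covered by that many sets of diameter at most $\eps\delta$. Since $\eps$ is arbitrary, the range of $H$ has Lebesgue measure zero.

On the other hand, the internal function $\tau\mapsto\oT_\tau(f)$ has the intermediate value property, by transfer. So the range of $H$ is an interval. It is therefore a single point. \qed

\section{Proof of Propositions \ref{Thick} and \ref{Pair}}\label{GvN}

\subsection{An Inverse Theorem for local box norms}

\begin{defn}[Box norms]
For probability measures $\nu_1,\dots,\nu_k$ on $\R^d$ and bounded $f:\T^d\to\R$, let
\[
\|f\|^{2^k}_{\nu_1,\dots,\nu_k}=\int_{\T^d}\int\prod_{\omega\in\{0,1\}^k}f\Bigl(x+\sum_lh_l^{\omega_l}\Bigr)\prod_ld\nu_l(h_l^0)\,d\nu_l(h_l^1)\,dx.
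\]
\end{defn}

The inner integral is non-negative for each $x$. If $\widetilde\nu$ denotes the reflection of $\nu$, then for $k\geq2$
\begin{equation}\label{rec}
\|f\|^{2^k}_{\nu_1,\dots,\nu_k}=\int\|f\cdot f(\cdot+h)\|^{2^{k-1}}_{\nu_2,\dots,\nu_k}\,d(\nu_1*\widetilde\nu_1)(h).
\end{equation}
In particular this quantity is monotone in each of the measures $\nu_l*\widetilde\nu_l$. If $|b_l|\leq1$ and $b_l(x,h)$ does not depend on $h_l$, then $k$ applications of Cauchy--Schwarz give
\begin{equation}\label{CS}
\Bigl|\iint f(x+h_1+\cdots+h_k)\prod_lb_l(x,h)\prod_ld\nu_l(h_l)\,dx\Bigr|\leq\|f\|_{\nu_1,\dots,\nu_k}.
\end{equation}

The theorem of Green, Tao and Ziegler \cite{GTZ} states the following. Given $k\geq2$ and $\delta>0$, there are $c,C>0$ and finitely many nilmanifolds such that every $f:[N]\to[-1,1]$ with $\|f\|_{U^k[N]}\geq\delta$ satisfies $|\E_{m\in[N]}f(m)F(a^mb\Gamma)|\geq c$. Here $G/\Gamma$ is one of these nilmanifolds, $a,b\in G$, and $F$ is bounded by $1$ and $C$-Lipschitz. By Arzel\`a--Ascoli we may take $F$ to be real and to come from a finite list. We need a continuous version.

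\begin{lem}[Inverse Theorem]\label{Inv}
Let $f$ be bounded and internal with $E_Rf=0$, and let $k\geq2$ be standard. If $\nu_1,\dots,\nu_k$ are internal, are supported in $\{|h|\leq CR\}$ for a standard $C$, and have densities $O(R^{-d})$, then $\|f\|_{\nu_1,\dots,\nu_k}\approx0$.
\end{lem}

\begin{proof}
We first prove a standard statement: if $f:[0,1)^d\to[-1,1]$ and $\|f\|_{U^k(\R^d)}\geq\delta$, then $|\int f(x)F(\phi(x)\Gamma)\,dx|\geq c(k,d,\delta)>0$ for some polynomial map $\phi$, where $G/\Gamma$, $F$ and $\deg\phi$ come from a finite list depending on $k,d,\delta$.

By approximation we may suppose that $f(x)=f'(\lfloor Nx\rfloor)$, with $f'$ supported on $\{0,\dots,N-1\}^d$. Then $\|f\|_{U^k}^{2^k}$ is an average of normalized Gowers inner products of translates of $f'$. So the normalized Gowers norm of $f'$ is bounded below. The map $\ell(m)=\sum_j(2N)^{j-1}m_j$ is a Freiman isomorphism on this box, so it preserves parallelepipeds. By \cite{GTZ}, $f'(m)$ correlates with $F(\phi_0(m)\Gamma)$, where $\phi_0(y)=a^{\ell(y)}b$.

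We remove the integer part by a suspension. Let $\mathcal P$ be the group of maps $\exp(\sum_\alpha y^\alpha X_\alpha)$ from $\R^d$ to $G$ with $X_\alpha\in\fg_{(|\alpha|)}$, where $\fg_{(0)}=\fg$. The maps in $\mathcal P$ that send $\Z^d$ into $\Gamma$ form a discrete subgroup $\mathcal P_\Gamma$. Its logarithms span the Lie algebra of $\mathcal P$, so it is a lattice. Let $G'=\R^d\ltimes\mathcal P$, with product
\[
(u,\phi)(u',\phi')=(u+u',\phi(\cdot-u')\phi').
\]
This group is nilpotent and simply connected, and $\Gamma'=\Z^d\ltimes\mathcal P_\Gamma$ is a lattice in it. Fix $\beta\in C_c((0,1)^d)$ of integral $1$. The formula
\[
F'((u,\phi)\Gamma')=\sum_{m\in\Z^d}\beta(u-m)F(\phi(m)\Gamma)
\]
defines a continuous function on $G'/\Gamma'$. The map $x\mapsto(Nx,\phi_0)=(Nx,1)(0,\phi_0)$ is polynomial of bounded degree, and
\[
\int f(x)F'((Nx,\phi_0)\Gamma')\,dx=N^{-d}\sum_mf'(m)F(\phi_0(m)\Gamma).
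\]
This proves the standard statement.

Now let $f$ be as in the lemma, and split the integral over $x$ in the box norm into the dyadic cubes $Q$ at scale $R$. For $x\in Q$, only the values of $f$ on $O(1)$ nearby cubes matter. Restrict $f$ to these cubes, extend the $x$-integral to $\R^d$, and bound each $\nu_l*\widetilde\nu_l$ by $O(R^{-d})$ times Lebesgue measure. With the triangle inequality this yields
\[
\|f\|^{2^k}_{\nu_1,\dots,\nu_k}=O\Bigl(R^{-dk}\sum_Q\|f1_Q\|_{U^k(\R^d)}^{2^k}\Bigr).
\]
If the left side is not infinitesimal, the standard statement applies, after rescaling, on a non-infinitesimal proportion of the cubes. By pigeonholing we may use the same nilmanifold, function and sign on all of them. The indicator of their union is an $R$-local nilsequence. So $f$ has non-infinitesimal correlation with an $R$-local nilsequence, contradicting $E_Rf=0$.
\end{proof}

For $u\in\R^d$ let $[u]$ denote the uniform probability measure on the segment from $0$ to $u$.

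\begin{lem}[Rotating segments]\label{Seg}
Let $f$ be bounded and internal with $E_Rf=0$, and let $k\geq2$ be standard. If each $|u_l|/R$ is bounded above and below by positive standard constants, then
\[
\int_{SO(d)}\|f\|_{[Uu_1],\dots,[Uu_k]}\,dU\approx0.
\]
\end{lem}

\begin{proof}
We use the qualitative Bessel inequality for box norms \cite[Section 1.5]{TZ}. Let $Q_{i,1},\dots,Q_{i,k}$, for $i$ in a finite set, be symmetric generalized arithmetic progressions of rank at most $s$ in a countable abelian group acting on a probability space. Let $|f|\leq1$. The inequality states that
\[
\E_{i,j}\|f\|_{(\eps Q_{i,a}+\eps Q_{j,b})_{1\leq a,b\leq k}}\leq\eps
\quad\Longrightarrow\quad
\E_i\|f\|_{Q_{i,1},\dots,Q_{i,k}}\leq c_{k,s}(\eps),
\]
where $c_{k,s}(\eps)\to0$ as $\eps\to0$. Here progressions and their sums are counted with multiplicity, and $\eps Q$ is obtained by multiplying the lengths of $Q$ by $\eps$.

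For a fixed bounded $f$ on $\T^d$, the box norm is continuous in the measures for the weak topology, and is unchanged by translating them. By discretizing, the inequality therefore holds for convolutions of at most $s$ measures $[u]$ that depend continuously on a parameter in a compact probability space. We only need to replace the bound $\eps$ in the hypothesis by $\eps/2$.

Suppose the lemma fails, and apply the contrapositive $J$ times, where $2^J\geq d$. We obtain a non-infinitesimal average, over independent rotations $U_1,\dots,U_{2^J}$, of a box norm of standard order. Each of its measures has the form
\[
[\eps U_1u_{l_1}]*\cdots*[\eps U_{2^J}u_{l_{2^J}}]
\]
with $\eps>0$ standard. For Loeb almost all rotations, the vectors $U_ju_{l_j}/R$ with $j\leq d$ have non-infinitesimal determinant. These measures then have densities $O(R^{-d})$, and the box norm is infinitesimal by Lemma \ref{Inv}. This is a contradiction.
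\end{proof}

\subsection{Generalized von-Neumann inequalities}

We will remove nilsequences from our averages by means of the following well-known fact; compare \cite[Section 11 and Appendix E]{GT1}.

\begin{lem}\label{cube}
Fix a nilmanifold $G/\Gamma$ and a degree $s\geq1$, and let $k$ be large enough in terms of these. For $F\in C(G/\Gamma)$ and $\eps>0$ there are finitely many $F_{\alpha,\omega}\in C(G/\Gamma)$ such that
\[
\Bigl|F\bigl(\phi(y_1+\cdots+y_k)\Gamma\bigr)-\sum_\alpha\prod_{\omega\subsetneq\{1,\dots,k\}}F_{\alpha,\omega}\Bigl(\phi\Bigl(\sum_{l\in\omega}y_l\Bigr)\Gamma\Bigr)\Bigr|\leq\eps
\]
for all polynomial maps $\phi:\R^m\to G$ of degree at most $s$ and all $y_l\in\R^m$.
\end{lem}

\begin{proof}
These maps are adapted to the filtration $G_0=G$, $G_j=G_{(\lceil j/s\rceil)}$. They therefore send parallelepipeds into the compact space of Host--Kra cubes in $(G/\Gamma)^{2^k}$. When $G_k$ is trivial, the last vertex of such a cube is a continuous function of the others; see \cite[Section 6]{GT2} and \cite{HK}. Now apply Stone--Weierstrass.
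\end{proof}

The second step of the next proof enlarges the scale at which we have control. It is related to the linearization in \cite{CDR} and to the seminorm smoothing of \cite{FrK}.

\begin{proof}[Proof of Proposition \ref{Thick}]
We may assume that $|f_j|\leq1$. Put $w_j=v_j-v_0$ and $M=tU$, where $t$ is uniform in $[1,1+\tau]$. Then $\oT_\tau(f)=\E_{x,M}\prod_jf_j(x+Mw_j)$.

\smallskip
\emph{Step 1: if $E_{\tau^2}f_0=0$, then $\oT_\tau(f)=0$.}
Average over $s_1,\dots,s_n\in[0,\tau^2]$ the substitution
\[
t\mapsto t+\sum_js_j,\qquad x\mapsto x-\sum_js_jUw_j.
\]
It costs $O(\tau)$, and it makes the factor $f_j$ independent of $s_j$ for $j\geq1$. Apply \eqref{CS} and Lemma \ref{Seg}.

\smallskip
\emph{Step 2: let $r=\tau^c$ with $c>0$ standard, and let $R=r^{2/3}$. If $f_1,\dots,f_n$ are $\ZZ_r$-measurable and $E_Rf_0=0$, then $\oT_\tau(f)=0$.}
We may assume that $f_1,\dots,f_n$ are $r$-local nilsequences. Choose a standard $L\geq2$ with $R^L/\tau\approx0$, and let $\zeta(\theta)$ be the Taylor polynomial of degree $L$ of $e^{\sqrt{-1}\theta/2}$. Let $C(\theta)$ act as multiplication by $\zeta(\theta)^2$ on $\Pi$ and by $|\zeta(\theta)|^2$ on $\Pi^\perp$.

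The matrix $C(\theta)$ is a polynomial in $\theta$, with $C(0)=I$ and $C'(0)=X$. It equals a rotation times the scalar $|\zeta(\theta)|^2=1+O(|\theta|^L)$. For $\theta=O(R)$, the laws of $M$ and $MC(\theta)$ therefore differ infinitesimally in total variation.

Take a large standard $k$, and independent uniform $\theta_{il}\in[0,R]$ for $1\leq i\leq n$, $1\leq l\leq k$. Replace $M$ by $MC(\sum\theta_{il})$ and $x$ by $x-\sum\theta_{il}MXw_i$. The argument of $f_j$ becomes
\[
x+M\Bigl(C\Bigl(\sum_{i,l}\theta_{il}\Bigr)w_j-\sum_{i,l}\theta_{il}Xw_i\Bigr).
\]
For $j\geq1$, fix all variables except $\theta_{j1},\dots,\theta_{jk}$. This point is then a polynomial in $\theta_{j1}+\cdots+\theta_{jk}$ of degree at most $2L$, with derivative $O(R)$. It moves by only $O(R^2)$, and $R^2/r\approx0$. Outside a set of $x$ of infinitesimal measure, it thus stays in a single dyadic cube at scale $r$.

The degree $2L$ does not depend on $k$, so Lemma \ref{cube} applies if $k$ is large enough. Up to an error $\eps$, it expresses the factor $f_j$ as a finite sum of products of bounded functions, each of which omits some $\theta_{jl}$. The argument of $f_0$ is $x-\sum\theta_{il}MXw_i$. By \eqref{CS},
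\[
|\oT_\tau(f)|\leq O(\eps)+O_\eps(1)\,\E_M\|f_0\|_{([RMXw_i])_{1\leq i\leq n,\,1\leq l\leq k}}.
\]
The last average is infinitesimal by \eqref{X} and Lemma \ref{Seg}. This proves Step 2.

\smallskip
Both steps hold with any vertex in place of $v_0$. Replacing one function at a time, we get $\oT_\tau(f)=\oT_\tau(E_{r_j}f)$ for $r_j=\tau^{2(2/3)^j}$ and every standard $j\geq0$. Given $r\leq\tau^c$, choose $j$ with $r_j\geq r$. Since $E_{r_j}E_r=E_{r_j}$, applying this identity to $f$ and to $E_rf$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pair}]
We may assume that $(i,j)=(0,1)$, that all the functions are bounded by $1$, and that $f_2,\dots,f_n$ are $r$-local nilsequences. Put $R=r^2$ and $w_l=v_l-v_1$, so that $T_1(f)=\E_{x,U}\prod_lf_l(x+Uw_l)$.

Let $\nu$ be uniform on $[0,R]^d$. Replace $x$ by $x+h_1+\cdots+h_k$, where the $h_l$ have law $\nu$, and replace $U$ by $Ue^{\theta X}$, where $\theta$ is uniform in $[0,R]$. The factor $f_1$ does not depend on $\theta$. As $R/r\approx0$, Lemma \ref{cube} expands $f_2,\dots,f_n$ as before into factors that each omit some $h_l$. Hence
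\[
|T_1(f)|\leq O(\eps)+O_\eps(1)\,\E_U\|f_0\|_{\nu_U,\nu,\dots,\nu},
\]
where $\nu_U$ is the law of $Ue^{\theta X}w_0$.

The measure $\E_U\,\nu_U*\widetilde\nu_U$ is rotation invariant. By \eqref{X}, its radial part is supported in $[0,O(R)]$ and has density $O(1/R)$. Apart from a piece of mass $O(\kappa)$, it is therefore at most $O_\kappa(1)\,\nu'*\widetilde\nu'$, where $\nu'$ is uniform on a cube of side comparable to $R$. Here $\kappa>0$ is any standard number. By \eqref{rec} and Lemma \ref{Inv}, the average over $U$ is infinitesimal.
\end{proof}

\section{Proof of Proposition \ref{Stable}, Part I: Polynomial Relations}\label{Rel}

A \emph{similarity} is a map $v\mapsto x+tUv$ with $t>0$ and $U\in SO(d)$. For $y=(x,Y)\in\R^d\times\mathfrak{so}(d)\cong\R^m$ we write
\[
g_{y,t}\,v=x+te^Yv,\qquad g_y=g_{y,1}.
\]
An estimate holds \emph{near $v$} if it holds at all points $v+O(\rho)$. In this section and the next, implied constants may depend on all the standard data, including degrees. The point is that the \emph{exponents} of $\rho$ do not.

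Our aim here is to show that an approximate linear relation between polynomials at the vertices can be corrected to an exact one, which then holds for all similar copies of $P$.

\begin{propn}[Correcting relations]\label{Correct}
There is a standard $B=B(P)\geq1$ with the following property. Let $V_0,\dots,V_n$ be standard finite-dimensional real vector spaces, and let $\fh$ be a standard subspace of $V=\bigoplus V_i$. Let $p_i:\ns\R^d\to\ns V_i$ be polynomials, and write $p[g]=(p_i(gv_i))_i$. Suppose that
\[
\operatorname{dist}(p[g_y],\ns\fh)=O(1)\qquad\text{for }|y|\leq\rho.
\]
Then there are polynomials $q_i$, with $q_i=O(\rho^{-B})$ near $v_i$, such that $(p-q)[g]\in\ns\fh$ for every similarity $g$.
\end{propn}

\subsection{Three lemmas}

Write $\|w\|_\rho=\sup_{|y|\leq\rho}|w(y)|$.

\begin{lem}\label{jet}
Let $\VV$ be a standard finite-dimensional normed space of real-analytic functions on a Euclidean space. There is $K(\VV)$ such that every nonzero $w\in\ns\VV$ satisfies $\|w\|_\VV=O(\rho^{-K(\VV)}\|w\|_\rho)$.

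Moreover, for bounded $y$, the function $w(\rho y)/\|w\|_\rho$ is infinitely close, with all its derivatives, to a nonzero standard polynomial. In particular $\partial^\alpha w=O(\rho^{-|\alpha|}\|w\|_\rho)$ near $0$.
\end{lem}

\begin{proof}
Choose $K$ such that the map sending $w$ to its Taylor polynomial $w_K$ of degree $K$ is injective on $\VV$. Then $\|w_K\|_\rho\geq c\rho^K\|w\|_\VV$. For bounded $y$, the function $(w-w_K)(\rho y)$ and all its derivatives in $y$ are $O(\rho^{K+1}\|w\|_\VV)$. Both assertions follow.
\end{proof}

Let $\VV_s$ be the space of functions of $y=(x,Y)$ that are polynomials of degree at most $s$ in the entries of $x$ and $e^Y$. The next proof eliminates unknown functions by differentiating, as in Abel's method for functional equations.

\begin{lem}[Relations have bounded degree]\label{degree}
There are $s$ and $K_1$, depending only on $P$, with the following property. If $p_0,\dots,p_n$ are real polynomials and $\sum_ip_i(g_yv_i)=O(1)$ for $|y|\leq\rho$, then $\partial^\alpha p_i=O(\rho^{-K_1})$ near $v_i$ for all $|\alpha|=s+1$.
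\end{lem}

\begin{proof}
Put $u(x,U)=\sum_ip_i(x+Uv_i)$. For $0\leq a,i\leq n$ define the polynomial
\[
M_{ai}(\xi)=\partial_\theta^a\exp\bigl((e^{\theta X}v_i-v_i)\cdot\xi\bigr)\big|_{\theta=0}=(Xv_i\cdot\xi)^a+\text{terms of lower degree}.
\]
By Taylor's formula,
\[
\partial_\theta^au(x,Ue^{\theta X})\big|_{\theta=0}=\sum_i\bigl(M_{ai}(U^{-1}\nabla)p_i\bigr)(x+Uv_i).
\]
The determinant $W=\det(M_{ai})$ has degree $b=n(n+1)/2$. Its leading form is the Vandermonde product $W_0(\xi)=\prod_{i<j}\bigl(X(v_j-v_i)\cdot\xi\bigr)$.

Multiplying by the adjugate matrix expresses $(W(U^{-1}\nabla)p_i)(x+Uv_i)$ in terms of derivatives of $u$ of order at most $b$. By the last assertion of Lemma \ref{jet},
\[
(W(U^{-1}\nabla)p_i)(v)=O(\rho^{-b})\qquad\text{for }v=v_i+O(\rho),\quad U=e^Y,\quad Y=O(\rho).
\]
For fixed $v$, the left side is a function of $Y$ that lies in $\ns\VV_b$. By the first assertion of Lemma \ref{jet},
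\begin{equation}\label{allU}
W(U\nabla)p_i=O(\rho^{-b-K(\VV_b)})\quad\text{near }v_i,\quad\text{for every }U\in SO(d).
\end{equation}

We claim that the polynomials $W(U\xi)$, $U\in SO(d)$, have no common zero $\xi\in\mathbb C^d\setminus\{0\}$. Suppose that $\xi$ is one. Let $R_\theta$ be the rotations of a coordinate plane on which $\xi$ has nonzero projection. Then
\[
R_\theta\xi=e^{\sqrt{-1}\theta}\zeta_++e^{-\sqrt{-1}\theta}\zeta_-+\zeta_0,
\]
and one of $\zeta_\pm$, call it $\zeta$, is nonzero. The extreme Fourier coefficients of $\theta\mapsto W(UR_\theta\xi)$ are $W_0(U\zeta_\pm)$. So $W_0(U\zeta)=0$ for all $U$. Since $SO(d)$ is a connected analytic manifold, one of the factors $X(v_j-v_i)\cdot U\zeta$ vanishes for all $U$. The rotations of a nonzero real vector span $\R^d$, so $\zeta=0$. This contradiction proves the claim.

By the Nullstellensatz there is $s$ such that each monomial of degree $s+1$ is a finite sum $\sum_jA_j(\xi)W(U_j\xi)$. The polynomials $A_j$ and rotations $U_j$ depend only on $P$ and the monomial. Apply $A_j(\nabla)$ to \eqref{allU}, which costs a factor $O(\rho^{-\deg A_j})$.
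\end{proof}

\begin{lem}[Relations survive dilation]\label{sphere}
If real polynomials $p_i$ satisfy $\sum_ip_i(x+Uv_i)=0$ for all $x\in\R^d$ and $U\in SO(d)$, then
\[
u(x,U,t):=\sum_ip_i(x+tUv_i)=0\qquad\text{for all }x,U,t.
\]
\end{lem}

\begin{proof}
We induct on the largest degree. The polynomials $\Delta p_i$ satisfy the same hypothesis, so we may assume that $\Delta_xu$ vanishes identically.

Let $L_{jk}$ be differentiation in $U$ along left multiplication by the rotations of the $(j,k)$ coordinate plane, and put $\mathcal L=\sum_{j<k}L_{jk}^2$. The formula for the Laplacian in polar coordinates says that the $i$th summand of $u$ is annihilated by
\[
(t\partial_t)^2+(d-2)t\partial_t+\mathcal L-t^2|v_i|^2\Delta_x.
\]
Since $|v_i|$ does not depend on $i$, this operator annihilates $u$. Writing $u=\sum_{a\geq0}t^au_a(x,U)$, we get $\mathcal Lu_a=-a(a+d-2)u_a$. These eigenvalues are distinct, and $\sum_au_a=0$ by hypothesis. So every $u_a$ is zero.
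\end{proof}

\subsection{Proof of Proposition \ref{Correct}}

Write $p_i=p_i'+p_i''$, where $p_i'$ is the Taylor polynomial of degree $s$ at $v_i$. Let $(\ell_0,\dots,\ell_n)$ be a standard linear functional on $V$ that vanishes on $\fh$. Lemma \ref{degree} applies to the polynomials $\ell_ip_i$, and gives $\ell_ip_i''=O(\rho^{-K_1})$ near $v_i$.

The common kernel of all such $\ell_i$ is $\fh\cap V_i$. Let $\pi_i$ be a standard projection of $V_i$ with this kernel, and put $q_i''=\pi_ip_i''$. Then $q_i''=O(\rho^{-K_1})$ near $v_i$, and $(p''-q'')[g]\in\ns\fh$ for all $g$.

Consider the standard linear map $S$ which sends a tuple $w$ of polynomials of degree at most $s$ to the function $y\mapsto w[g_y]\bmod\fh$. It takes values in $\VV_s\otimes(V/\fh)$. By the hypothesis and the last paragraph, $\|Sp'\|_\rho=O(\rho^{-K_1})$. Applying Lemma \ref{jet} to each coordinate shows that $Sp'$ has norm $O(\rho^{-B})$, where $B=K_1+K(\VV_s)+1$.

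A standard right inverse of $S$ on its image now gives a tuple $q'$ with coefficients $O(\rho^{-B})$ and $Sq'=Sp'$. Put $q=q'+q''$. Then $(p-q)[g_y]\in\ns\fh$ for all $y$. Every rotation has the form $e^Y$, so Lemma \ref{sphere} extends this to all similarities. \qed

\section{Proof of Proposition \ref{Stable}, Part II: Nilsequences}\label{Nil}

\subsection{Equidistribution on small balls}

Call an internal map $\Phi:\ns\R^m\to\ns G$ \emph{admissible} if the coordinates of $\log\Phi$ lie in $\ns\VV$ for some $\VV$ as in Lemma \ref{jet}. In this subsection $m$ is arbitrary. Admissible maps form a group that contains the constants. The coordinates of $(\partial_j\Phi)\Phi^{-1}$ also lie in a space of this kind.

The \emph{law} of $\Phi$ at scale $\rho$ is the Radon measure $\nu$ on $\R^m\times G/\Gamma$ defined by
\[
\int\psi\,d\nu\approx\int\psi(y,\Phi(\rho y)\Gamma)\,dy\qquad(\psi\in C_c(\R^m\times G/\Gamma)).
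\]
We disintegrate it as $d\nu_y\,dy$, and call $\Phi$ \emph{equidistributed} if almost every $\nu_y$ is Haar measure. A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$.

The next lemma is a continuous analogue of the equidistribution and factorization theorems of Green and Tao \cite{GT2}. For related results on dilated curves see \cite{KSS}.

\begin{lem}\label{Equi}
Let $\Phi$ be admissible.
\begin{itemize}
\item[(a)] If $\|\eta\circ\Phi-\eta(\Phi(0))\|_\rho$ is infinite for every nontrivial horizontal character $\eta$, then $\Phi$ is equidistributed.
\item[(b)] In general $\Phi=\beta\Psi\gamma$, where $\gamma\in\ns\Gamma$ and $\beta,\Psi$ are admissible maps with the following properties. There is a standard continuous map $\bar\beta$ with $\beta(\rho y)\approx\bar\beta(y)$ for bounded $y$. There is a standard rational subgroup $L$ such that $\Psi$ takes values in $\ns L$ and is equidistributed in $L/(L\cap\Gamma)$. If $\Phi$ is polynomial, so is $\Psi$.
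\end{itemize}
\end{lem}

In the situation of (b), almost every $\nu_y$ is the translate by $\bar\beta(y)$ of Haar measure on $L\Gamma/\Gamma$.

\begin{proof}
(a) We induct on $\dim G$, and may assume that $G$ is nontrivial. The hypothesis passes to quotients, and there are only countably many rational subgroups. So for almost every $y$, the measure $\nu_y$ projects to Haar measure on $G/N\Gamma$ for every nontrivial normal rational subgroup $N$.

By hypothesis there is $j$ such that $w=(\partial_j\Phi)\Phi^{-1}$ has $\rho\|w\|_\rho$ infinite. By Lemma \ref{jet}, $w(\rho y)/\|w\|_\rho\approx u(y)$ for a nonzero standard polynomial $u:\R^m\to\fg$. For smooth compactly supported $\psi$, divide the identity
\[
\int\partial_{y_j}\bigl[\psi(y,\Phi(\rho y)\Gamma)\bigr]\,dy=0
\]
by $\rho\|w\|_\rho$ and take standard parts. This shows that the derivative of $\psi$ along the vector field $u(y)$ has $\nu$-integral zero. Hence, for almost every $y$, the measure $\nu_y$ is invariant under the flow $\exp(su)$, where $u=u(y)\neq0$.

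Fix a point $y$ with these properties. Let $\mathfrak n$ be the smallest rational subalgebra containing $\operatorname{Ad}(G)u$. It is invariant under $\operatorname{Ad}(\Gamma)$, and $\Gamma$ is Zariski dense, so $N=\exp\mathfrak n$ is normal.

For a rational subalgebra $\mathfrak m\subsetneq\mathfrak n$, the set of $g$ with $\operatorname{Ad}(g^{-1})u\in\mathfrak m$ is a proper algebraic subset of $G$, invariant under the centre. Since $\nu_y$ projects to Haar measure modulo the centre, the image of this set is $\nu_y$-null. So for $\nu_y$-almost every $g\Gamma$, the vector $\operatorname{Ad}(g^{-1})u$ lies in no proper rational subalgebra of $\mathfrak n$.

By the classical theorem on nilflows \cite{AGH}, such a vector generates a uniquely ergodic flow on $N/(N\cap\Gamma)$. Thus $\exp(su)g\Gamma$ equidistributes in the fibre $Ng\Gamma/\Gamma$. Averaging along the flow, we see that a continuous function and its average over these fibres have the same $\nu_y$-integral. As $\nu_y$ projects to Haar measure on $G/N\Gamma$, it is Haar measure.

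(b) Write $\Phi(0)=c\gamma$ with $c$ bounded and $\gamma\in\ns\Gamma$. Replacing $\Phi$ by $c^{-1}\Phi\gamma^{-1}$, we may assume that $\Phi(0)=1$. If (a) does not apply, then $\|\eta\circ\Phi\|_\rho=O(1)$ for some nontrivial $\eta$. Choose $Z\in\fg$ with $\eta(\exp Z)=1$, and write $\Phi=\exp((\eta\circ\Phi)Z)\,\Phi'$. The first factor has the property required of $\beta$, by Lemma \ref{jet}. The second takes values in the proper rational subgroup $\ker\eta$. Now induct on the dimension.
\end{proof}

We will twice use the following change of variables. If $|y'|=O(\kappa\rho)$ with $\kappa\leq1$, then for bounded $y$
\begin{equation}\label{shift}
g_{\rho y}\,g_{y'}=g_{\rho y''},\qquad y''=y+O(\kappa),\qquad\frac{\partial y''}{\partial y}\approx I.
\end{equation}

\subsection{Nilsequences of bounded step}

Factorizing one character at a time would lose a power of $\rho$ for each dimension of the group. We induct on the step instead, a device used by Leng \cite{Le} in quantitative equidistribution.

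\begin{lem}\label{Step}
Put $D_0=1$ and $D_k=(kB+2)D_{k-1}$, with $B$ from Proposition \ref{Correct}.

Let $G_i/\Gamma_i$ be nilmanifolds for $0\leq i\leq n$, let $H$ be a rational subgroup of $\prod G_i$, and let $\Lambda=H\cap\prod\Gamma_i$. Let $\phi_i:\ns\R^d\to\ns G_i$ be polynomial maps such that $\Phi(g):=(\phi_i(gv_i))_i$ lies in $\ns H$ for every similarity $g$. Let $a\in C_c(\R^m)$, let $F:H/\Lambda\to\mathbb C$ be continuous and $H_{(k+1)}$-invariant, and set
\[
I(t)=\int a(y)F(\Phi(g_{\rho y,t})\Lambda)\,dy.
\]
Then $I(t)\approx I(1)$ whenever $t-1=O(\rho^{D_k})$.
\end{lem}

\begin{proof}
If $k=0$ then $F$ is constant. Let $k\geq1$. By uniform approximation and linearity, we may assume that $F(hp)=\chi(h)F(p)$ for all $h\in H_{(k)}$, where $\chi$ is a character of $H_{(k)}/H_{(k+1)}$.

There is nothing to prove if both $I(1)$ and $I(t)$ are infinitesimal. Replacing $\phi_i(v)$ by $\phi_i(tv)$, and $t$ by $1/t$, interchanges these two numbers up to infinitesimals. So we may assume that $I(1)$ is not infinitesimal.

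\smallskip
\emph{Lowering the step.}
Apply Lemma \ref{Equi}(b) in $H$ to the map $y\mapsto\Phi(g_y)$. Multiplying the $\phi_i$ on the right by constants, we may assume that $\gamma=1$. Then
\[
I(1)\approx\int a(y)\int_{L/(L\cap\Lambda)}F(\bar\beta(y)p)\,dp\,dy.
\]
The group $H_{(k)}$ is central modulo $H_{(k+1)}$. Translating $p$ by $h\in L_{(k)}$ therefore multiplies the right side by $\chi(h)$, so $\chi$ is trivial on $L_{(k)}$.

Let $H'=LH_{(2)}$, a normal rational subgroup of $H$, and let $\fh'$ be its Lie algebra. Since $H'_{(k)}\subseteq L_{(k)}H_{(k+1)}$, the function $F$ is $H'_{(k)}$-invariant. So are its left translates, by normality.

\smallskip
\emph{Factorizing at each vertex.}
The group $H/H'$ is abelian, and $\Phi(g_y)$ is bounded modulo $H'$ for $|y|\leq\rho$. So Proposition \ref{Correct} applies to $p_i=\log\phi_i$ and the subspace $\fh'$. Let $q$ be the resulting tuple, and put $\phi_i'=\exp(-q_i)\phi_i$. For every similarity $g$ we have $q[g]\in\ns\fh$ and
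\[
\Phi(g)=\exp(q[g])\,\Phi'(g),\qquad\Phi'(g):=(\phi'_i(gv_i))_i\in\ns H'.
\]

\emph{Passing to a smaller scale.}
Let $\rho'=\rho^{kB+2}$, so that $t-1=O((\rho')^{D_{k-1}})$. Fix $a'\in C_c(\R^m)$ of integral $1$. By \eqref{shift}, for $s\in\{1,t\}$,
\begin{equation}\label{sub}
I(s)\approx\int a(y)\int a'(y')F\bigl(\Phi(g_{\rho y}\,g_{\rho'y',s})\Lambda\bigr)\,dy'\,dy.
\end{equation}
Fix a bounded $y$, and write $g=g_{\rho y}$ and $g'=g_{\rho'y',s}$. We have $q[g]=O(\rho^{-B})$, and Lemma \ref{jet} gives $q[gg']-q[g]=O(\rho^{-B-1}\rho')$. In the group $H/H_{(k+1)}$, which has step at most $k$, the Baker--Campbell--Hausdorff formula gives
\[
\log\bigl(\exp(q[gg'])\exp(-q[g])\bigr)=O(\rho^{-kB-1}\rho')\approx0.
\]
Write $\exp(q[g])=c\mu$ with $c\in\ns H$ bounded and $\mu=(\mu_i)\in\ns\Lambda$. Let $\bar c$ be the standard part of $c$. Then
\[
F(\Phi(gg')\Lambda)\approx F\bigl(\bar c\,\mu\Phi'(gg')\mu^{-1}\Lambda\bigr).
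\]
Since $H'$ is normal, the polynomial maps $v\mapsto\mu_i\phi'_i(gv)\mu_i^{-1}$ satisfy the hypothesis of the lemma with $H'$ in place of $H$. The function $F(\bar c\,\cdot)$ on $H'/(H'\cap\Lambda)$ is $H'_{(k)}$-invariant.

By the case $k-1$ at scale $\rho'$, the inner integrals in \eqref{sub} for $s=1$ and $s=t$ are infinitely close. This holds for every bounded $y$, so $I(t)\approx I(1)$.
\end{proof}

\subsection{Reduction to step $n-1$}

We now prove Proposition \ref{Stable} with $D=2D_{n-1}+1$. The nilmanifolds may have any step. We will show that any two vertices are locally independent, which makes commutators of length $n$ irrelevant.

Let $z_i$ be built from $F_i\in C(G_i/\Gamma_i)$, put $\rho=r^2$, and let $s\in\{1,t\}$. Let $g$ range over the maps $v\mapsto x+Uv$ with $(x,U)\in\ns(\T^d\times SO(d))$. Fix $a_0\in C_c(\R^m)$ of integral $1$. By invariance,
\[
T_s(z)=\E_g\,I_g(s),\qquad I_g(s)=\int a_0(y)\prod_iz_i(g\,g_{\rho y,s}v_i)\,dy.
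\]
So it suffices to show that $I_g(t)\approx I_g(1)$ for Loeb almost every $g$.

\smallskip
\emph{The local picture.}
For almost every $g$, each point $gv_i$ is at distance at least $r^{3/2}$ from the boundary of its dyadic cube. For such $g$ there are polynomial maps $\phi_i$ with $z_i(gv)=F_i(\phi_i(v)\Gamma_i)$ near $v_i$. Lemma \ref{Equi}(b), applied to $\phi_i(v_i+\cdot)$, gives
\[
\phi_i(v_i+\rho x)\Gamma_i\approx\bar\beta_i(x)\,\psi_i(v_i+\rho x)\Gamma_i\qquad\text{for bounded }x.
\]
Here $\psi_i$ is polynomial, and $\psi_i(v_i+\cdot)$ is equidistributed in $L_i/\Lambda_i$, where $L_i$ is rational and $\Lambda_i=L_i\cap\Gamma_i$.

Put $H=\prod L_i$ and $\Lambda=\prod\Lambda_i$. Let $\nu^s$ be the law at scale $\rho$, on $\R^m\times H/\Lambda$, of the admissible map $y\mapsto(\psi_i(g_{y,s}v_i))_i$. For bounded $y=(x,Y)$ we have
\[
(g_{\rho y,s}v_i-v_i)/\rho\approx x+Yv_i=:x_i(y).
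\]
Consequently
\begin{equation}\label{local}
I_g(s)\approx\int a_0(y)\prod_iF_i\bigl(\bar\beta_i(x_i(y))p_i\bigr)\,d\nu^s(y,p).
\end{equation}
The integrand here does not depend on $s$.

\smallskip
\emph{Claim.} For almost every $g$, almost every $y$, and all $i\neq j$, the measure $\nu_y^s$ projects to Haar measure on $L_i/\Lambda_i\times L_j/\Lambda_j$.

\smallskip
To prove this, take $F\in C(G_i/\Gamma_i)$, $F'\in C(G_j/\Gamma_j)$ and $a\in C_c^\infty(\R^m)$ from countable dense families. Let $f,f'$ be the local nilsequences obtained from $z_i,z_j$ by replacing $F_i,F_j$ with $F,F'$. For standard $0<\kappa<1$, let $f_\kappa(x)$ be the mean of $f$ over the ball of radius $\kappa\rho$ about $x$. Set
\[
J_\kappa(g)=\int a(y)\,(f-f_\kappa)(g\,g_{\rho y,s}v_i)\,f'(g\,g_{\rho y,s}v_j)\,dy.
\]

Compose $g_{\rho y}$ on the right with the rotation $e^{\theta X}$ about the point $sv_j$, and average over $0\leq\theta\leq\kappa^{1/2}\rho$. By \eqref{shift} this changes $J_\kappa$ by $O(\kappa^{1/2})$. It does not affect the factor $f'$. With $w=v_i-v_j$, we obtain
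\[
\E_g|J_\kappa(g)|\leq O(\kappa^{1/2})+O(1)\,\bigl\|\E_\theta(f-f_\kappa)(x+sUe^{\theta X}w)\bigr\|_{L^2(dx\,dU)}.
\]
By Plancherel, \eqref{X} and the decay of $\widehat\sigma$, the square of this norm is
\[
O\Bigl(\sup_{\xi\neq0}\ \min\{1,\kappa\rho|\xi|\}^2\,(\kappa^{1/2}\rho|\xi|)^{-1/2}\Bigr)=O(\kappa^{1/4}).
\]
Hence $\E_g|J_\kappa(g)|=O(\kappa^{1/8})$.

On the other hand, put $M(x)=\int_{L_i/\Lambda_i}F(\bar\beta_i(x)p)\,dp$, a continuous function. By the equidistribution of $\psi_i$, the value $f_\kappa(g(v_i+\rho x))$ is infinitely close to the mean of $M$ over the ball of radius $\kappa$ about $x$. As $\kappa\to0$, the standard part of $J_\kappa(g)$ therefore tends to
\[
\int a(y)\Bigl(F\bigl(\bar\beta_i(x_i(y))p_i\bigr)-M(x_i(y))\Bigr)F'\bigl(\bar\beta_j(x_j(y))p_j\bigr)\,d\nu^s(y,p).
\]
By Fatou's lemma this limit is zero for almost every $g$, simultaneously for all our $a,F,F'$. For fixed $y$, the functions $F(\bar\beta_i(x_i(y))\,\cdot)$ are dense in $C(L_i/\Lambda_i)$, and likewise for $F'$. So under almost every $\nu_y^s$, the coordinate $p_i$ is Haar distributed and independent of $p_j$. Interchanging $i$ and $j$ completes the proof of the Claim.

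\smallskip
\emph{Conclusion.}
Fix $g$ for which the Claim holds for both values of $s$. By Lemma \ref{Equi}(b), there is a rational subgroup $L^s$ of $H$ such that almost every $\nu_y^s$ is a translate of Haar measure on $L^s\Lambda/\Lambda$. By the Claim, $L^s$ projects onto $L_i\times L_j$ for all $i\neq j$.

Fix $i$, and take any $n$ elements $Z_j$ $(j\neq i)$ of the Lie algebra of $L_i$. We can lift $Z_j$ to an element of the Lie algebra of $L^s$ whose $i$th coordinate is $Z_j$ and whose $j$th coordinate is zero. The iterated bracket of these lifts vanishes in every coordinate but the $i$th, where it is the bracket of the $Z_j$. Hence $L^s$ contains $\prod_i(L_i)_{(n)}=H_{(n)}$.

Since $H_{(n)}$ is normal, both $\nu^1$ and $\nu^t$ are $H_{(n)}$-invariant. We may thus replace the integrand in \eqref{local} by its average over the compact $H_{(n)}$-orbits. The result is a uniform limit of finite sums of products $a(y)F(p)$, supported in a fixed compact set, in which $F$ is $H_{(n)}$-invariant. Lemma \ref{Step}, with $k=n-1$ and the maps $\psi_i$, shows that each such product has the same integral against $\nu^1$ and $\nu^t$.

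Therefore $I_g(t)\approx I_g(1)$. This proves Proposition \ref{Stable}, and with it Theorems \ref{Main} and \ref{Prod}. \qed

\end{document}
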